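\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\del}{\partial}
\newcommand{\rd}{\mathrm d}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\hG}{\widehat G}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Ain}{A_{\rm in}}
\newcommand{\ret}{{\rm ret}}
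\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Global-in-time non-relativistic limit of the Maxwell--Dirac system in three space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Maxwell--Dirac system in three space dimensions when the speed of light $c$ is large. Its solutions are known to live for a time at least of order $\log c$, and to converge on bounded time intervals to solutions of a Schr\"odinger--Poisson system. We take smooth localized data, of any size, for which the Schr\"odinger--Poisson solution decays at the linear rate. First, we prove that the Maxwell--Dirac solution is global for all large $c$ and that the spinor decays like $t^{-3/2}$, uniformly in $c$. Second, we show that the charge density converges uniformly for all time. Third, we establish modified scattering uniformly in $c$, together with the convergence of the scattering data.
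\end{abstract}

\tableofcontents

\section{Introduction}

\paragraph{Model problem}
This paper concerns the Maxwell--Dirac system in $\RR^{1+3}$, in units where the speed of light $c$ is the only parameter:
\begin{equation}\label{MD}
\begin{aligned}
i\del_t\psi&=-ic\,\alpha^a\del_a\psi+c^2\beta\psi+(A^0-\alpha^aA^a)\psi,\\
(c^{-2}\del_t^2-\Delta)A^\mu&=\psi^*\alpha^\mu\psi,\qquad c^{-1}\del_tA^0+\del_aA^a=0 .
\end{aligned}
\end{equation}
The unknowns are a spinor $\psi$ with values in $\CC^4$ and a real potential $A=(A^\mu)$. Greek indices run from $0$ to $3$, Roman indices run from $1$ to $3$, and repeated indices are summed. The Hermitian matrices $\alpha^1,\alpha^2,\alpha^3$ and $\beta=\mathrm{diag}(I_2,-I_2)$ anticommute and square to $\alpha^0=I_4$. At $t=1$ we prescribe
\begin{equation}\label{data}
\psi=\psi_0,\qquad
A=\Big(\frac1{4\pi|x|}*|\psi_0|^2,\ \mathbf a_0\Big),\qquad
c^{-1}\del_tA=(0,\mathbf a_1).
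\end{equation}
Here $\psi_0,\mathbf a_0,\mathbf a_1\in C_c^\infty(\RR^3)$ do not depend on $c$, and $\mathbf a_0,\mathbf a_1$ are divergence free. Thus the initial field is the Coulomb field of the spinor plus a pulse of radiation, and the gauge condition propagates.

As $c\to\infty$, one expects $\psi\approx e^{-ic^2(t-1)\beta}v$, where $v$ solves the Schr\"odinger--Poisson system
\begin{equation}\label{SP}
i\del_tv=-\frac12\beta\Delta v+\Big(\frac1{4\pi|x|}*|v|^2\Big)v,\qquad v(1)=\psi_0 .
\end{equation}
The upper and lower halves of $v$ are called its electron and positron parts. System \eqref{SP} is $L^2$-subcritical and conserves the $L^2$ norm, so it has a global solution in the Schwartz class.

This limit was justified on bounded time intervals, for data in $H^1$, by Masmoudi and Nakanishi \cite{MN} and by Bechouche, Mauser and Selberg \cite{BMS}. The latter authors also bounded the lifespan from below by a multiple of $\log c$. Global-in-time non-relativistic limits are known for equations with short-range nonlinearities: see Nakanishi \cite{Na} for Klein--Gordon equations and Candy and Herr \cite{CH} for the cubic Dirac equation. The interaction in \eqref{MD} is long range, and solutions do not scatter linearly \cite{CL2}.

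For fixed $c$, small data global existence for \eqref{MD} is due to Georgiev \cite{Ge}; see also Flato, Simon and Taflin \cite{FST} and Psarelli \cite{Ps}. Modified scattering was studied in \cite{FST} and, more recently, by Herr, Ifrim and Spitz \cite{HIS} and by Cho and Lee \cite{CL}. These theorems do not reach the non-relativistic regime, even for small $\psi_0$. Indeed, the rescaling to $c=1$ turns $\psi_0$ into $c^{-2}\psi_0(x/c)$. This multiplies $\||x|\psi_0\|_{L^2}$ by $c^{1/2}$, so the weighted norms that have to be small diverge.

To our knowledge, it has remained open whether the solution of \eqref{MD}--\eqref{data} is global for all large $c$, and whether the limit holds on an infinite time interval. We answer both questions whenever the limit solution decays at the linear rate, that is,
\begin{equation}\label{disp}
\sup_{t\ge1}\,t^{3/2}\|v(t)\|_{L^\infty}<\infty .
\end{equation}

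\paragraph{Main results}

\begin{theorem}[Global existence]\label{thm1}
Consider data \eqref{data} for which the solution of \eqref{SP} satisfies \eqref{disp}. There are constants $c_0$ and $C$, depending only on $\psi_0,\mathbf a_0,\mathbf a_1$, such that for every $c\ge c_0$ the problem \eqref{MD}--\eqref{data} has a unique smooth solution on $[1,\infty)\times\RR^3$, and
\begin{equation}\label{decay}
|\psi(t,x)|\le Ct^{-3/2}.
\end{equation}
Moreover $|A(t,x)|\le Ct^{-1}$ for $t\ge2$ and $|x|\le ct/2$.
\end{theorem}

There is no smallness assumption. Condition \eqref{disp} holds for small $\psi_0$, as in the work of Hayashi and Naumkin \cite{HN}, and it also holds for many large data.

\begin{proposition}\label{examples}
There is an absolute constant $\epsilon_0>0$ such that \eqref{disp} holds whenever
\[
\|e^{-i\lambda\beta|x|^2/2}\psi_0\|_{H^4}^2\le\epsilon_0\lambda\qquad\text{for some }\lambda\ge1 .
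\]
In particular, it holds for $\psi_0=e^{i\lambda\beta|x|^2/2}\varphi$ with any $\varphi\in C_c^\infty$ and any sufficiently large $\lambda$.
\end{proposition}

\begin{remark}
By the finite-time convergence in \cite{MN,BMS}, the bound \eqref{decay} for all large $c$ implies \eqref{disp}. So our hypothesis is necessary for the conclusion. Not every solution of \eqref{SP} decays: the positron part is focusing, and its standing waves persist for \eqref{MD} \cite{CS}. We do not know whether \eqref{disp} holds for all data without positron part. We also assume more regularity and localization than \cite{MN,BMS}.
\end{remark}

Our second result says that the charge densities stay close forever.

\begin{theorem}[Uniform convergence]\label{thm2}
In the setting of Theorem \ref{thm1}, there are $\kappa>0$ and $C$, independent of $c\ge c_0$, such that
\[
\sup_{t\ge1}\Big(\big\||\psi(t)|^2-|v(t)|^2\big\|_{L^1}+t^3\big\||\psi(t)|^2-|v(t)|^2\big\|_{L^\infty}\Big)\le Cc^{-\kappa}.
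\]
\end{theorem}

To compare the wave functions themselves, we must first remove their phases. For $|x|<ct$ put
\begin{equation}\label{coord}
s=\sqrt{t^2-\frac{|x|^2}{c^2}},\qquad y=\frac xs,\qquad y^0=\frac ts=\sqrt{1+\frac{|y|^2}{c^2}},\qquad
S(y)=\frac{1+y^0+\alpha^ay^a/c}{\sqrt{2(1+y^0)}} .
\end{equation}
Define $\Psi$ and $w$ by
\begin{equation}\label{lens}
\psi(t,x)=s^{-3/2}\Psi(s,y),\qquad v(t,x)=t^{-3/2}e^{i\beta|x|^2/(2t)}w(t,x/t).
\end{equation}

\begin{theorem}[Modified scattering]\label{thm3}
In the setting of Theorem \ref{thm1}, there are bounded real functions $U_\infty^c(y)$ and $U_\infty(y)$ such that the profiles
\[
f^c(s,y)=e^{i(c^2(s-1)\beta+U^c_\infty(y)\log s)}S(y)^{-1}\Psi(s,y),\qquad
f(s,y)=e^{iU_\infty(y)\log s}w(s,y)
\]
have limits $f^c_\infty$ and $f_\infty$ as $s\to\infty$. There are $\kappa>0$ and $C$ such that, for all $c\ge c_0$, $s\ge1$ and $y\in\RR^3$,
\[
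|f^c-f^c_\infty|+|f-f_\infty|\le Cs^{-1/4},\qquad |f^c-f|\le Cc^{-\kappa}.
\]
In particular $|f^c_\infty-f_\infty|\le Cc^{-\kappa}$. Furthermore $|U^c_\infty-U_\infty|\le Cc^{-\kappa}$ for $|y|\le\sqrt c$.
\end{theorem}

The two phases differ in an essential way. Since $c^2s=c^2t-|x|^2/(2t)-|x|^4/(8c^2t^3)-\cdots$, they separate at times of order $c^2$. We make no attempt to optimize the exponents $\kappa$ and $1/4$.

\paragraph{Strategy of proof}
We start from the idea that Dong and Li \cite{DL} used to solve the cubic Dirac equation uniformly for masses in $[0,1]$. The hyperboloidal Dirac energy of Dong, LeFloch and Wyatt \cite{DLW} does not contain the mass, and the modified boosts of Bachelot \cite{Ba} commute with the Dirac operator for every mass. We use these facts in the opposite regime, where the mass tends to infinity. After division by $c$, the boosts converge to the Galilean vector fields, and the hyperboloidal coordinates converge to the lens transform in \eqref{lens}. Hence one family of energies controls the solution for all $c$.

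As in \cite{DW,DL}, we split the spinor into two parts adapted to the hyperboloids, which reveals a hidden structure in the nonlinearity. In our case the current is a slowly varying density transported along rays, plus a term oscillating with frequency $2c^2$. This is a form of Gordon's decomposition \cite{Go}. The density is controlled by integration along rays, in the spirit of Klainerman \cite{Kl} and LeFloch and Ma \cite{LM}, after one step of the Foldy--Wouthuysen transformation \cite{FW}.

Two further difficulties remain. First, the energy estimate for the wave equation loses powers of $c$. We replace it by a time-integrated bound on the retarded potential, which is uniform in $c$. Second, for large data the highest energy may grow like a large power of $s$. That power does not depend on the number of derivatives, so interpolation makes the growth harmless at the orders we need.

\paragraph{Outline}
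Section \ref{sec2} contains the hyperboloidal formulation, the structure of the current, and the estimates for retarded potentials and for the limit system. Theorem \ref{thm1} is proved in Section \ref{sec3}, Theorem \ref{thm2} in Section \ref{sec4}, and Theorem \ref{thm3} in Section \ref{sec5}.

\section{Preliminaries}\label{sec2}

\subsection{Notations}

We always take $c\ge2$, and no constant depends on $c$. Set $x^0=ct$, $\gamma^0=\beta$ and $\gamma^a=\beta\alpha^a$. For vectors $X,Y$ write
\[
X\cdot Y=X^0Y^0-X^aY^a,\qquad \gamma(X)=X^0\gamma^0-X^a\gamma^a .
\]
The Dirac equation then reads $i\gamma^\mu\del_\mu\psi=c\psi+c^{-1}\gamma(A)\psi$.

We use the coordinates \eqref{coord}, and put $\tau=\log s$ and $\ell=1+\log s$. The letter $p$ denotes an exponent, independent of $s$ and $c$, that may change between lines. The level set $\cH_s$ of $s$ has unit normal $n=(y^0,y/c)$. Let $\HH$ be $\RR^3_y$ with the metric $|\rd y|^2-c^2(\rd y^0)^2$. This is the hyperbolic space of curvature $-c^{-2}$. Its volume element is $\rd V=\rd y/y^0$, and we write $\rho=\rho(y,y')$ for its distance. For functions on $\HH$ we set
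\[
[h]_1=\|h\|_{L^1(\rd V)}+\|h\|_{L^\infty},\qquad [h]_2=\|h\|_{L^2(\rd V)}+\|h\|_{L^\infty}.
\]
Since $\rho^{-2}$ is locally integrable, uniformly in $c$,
\begin{equation}\label{kernel}
\sup_y\int(1+\rho^{-1})^2|h(y')|\,\rd V(y')\lesssim[h]_1 .
\end{equation}

Spinors and vectors are measured in the rest frame of $n$:
\[
\langle\Phi,\Phi'\rangle_n=\Phi^*(y^0-\alpha^ay^a/c)\Phi',\qquad |X|_n^2=2|X\cdot n|^2-X\cdot\overline X .
\]
These norms are Lorentz invariant and are Euclidean at $y=0$. Therefore any Lorentz covariant pointwise statement can be checked at $y=0$. With $\cJ^\mu(\Phi,\Phi')=\Phi^*\alpha^\mu\Phi'$, this gives
\begin{equation}\label{pointwise}
\begin{gathered}
|\gamma(X)\Phi|_n\le2|X|_n|\Phi|_n,\qquad |\cJ(\Phi,\Phi')|_n\le2|\Phi|_n|\Phi'|_n,\\
|X|_{n(y)}\le e^{\rho(y,y')/c}|X|_{n(y')} .
\end{gathered}
\end{equation}
Note that $e^{\rho(0,y)/c}=y^0+|y|/c\le2y^0$. The matrix $S$ is the boost from rest to $n$, so $|S\xi|_n=|\xi|$ and $\gamma(n)S=S\beta$.

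The boosts, divided by $c$, are
\[
G_a=t\del_a+c^{-2}x^a\del_t=y^0\del_{y^a}.
\]
On spinors we use the modified boosts $\hG_a=G_a-\alpha^a/(2c)$. On vector fields we use the Lie derivatives $\cL_a$ along $G_a$:
\[
(\cL_aX)^0=G_aX^0-c^{-1}X^a,\qquad(\cL_aX)^b=G_aX^b-c^{-1}\delta_{ab}X^0 .
\]
For a word $I$ in the letters $1,2,3$, of length $|I|$, we denote the corresponding products by $G^I$, $\hG^I$ and $\cL^I$. Direct computation gives $\cL_an=0$ and
\begin{equation}\label{leibniz}
\begin{gathered}
{}[\hG_a,\gamma^\mu\del_\mu]=0,\qquad[\hG_a,\gamma(X)]=\gamma(\cL_aX),\\
\cL_a\cJ(\Phi,\Phi')=\cJ(\hG_a\Phi,\Phi')+\cJ(\Phi,\hG_a\Phi').
\end{gathered}
\end{equation}
Since $\langle\Phi,\Phi'\rangle_n=n\cdot\cJ(\Phi,\Phi')$, the same Leibniz rule holds for $G_a\langle\Phi,\Phi'\rangle_n$.

\subsection{The Dirac energy on hyperboloids}

Define
\[
\cB=\gamma(n),\qquad \Gamma^\mu=\frac{\gamma^\mu-n^\mu\cB}{y^0},\qquad
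\cD=-i\cB\big(\Gamma^a\hG_a+c^{-1}\Gamma^0\big),\qquad \cA=s\,\cB\gamma(A).
\]
The matrices $\cB$ and $\cA$ are self-adjoint for $\langle\cdot,\cdot\rangle_n$, and $\cB^2=I_4$. For a spinor field $\Phi$ we put
\[
\|\Phi\|^2=\int|\Phi|_n^2\,\rd V,\qquad m_k(\Phi)=\max_{|I|\le k}|\hG^I\Phi|_n,\qquad X_k(\Phi)=\max_{|I|\le k}\|\hG^I\Phi\| .
\]

\begin{lemma}\label{lem-eq}
The Dirac equation is equivalent to
\begin{equation}\label{Psi}
i\del_s\Psi=\Big(c^2\cB+\frac cs\cD+\frac1s\cA\Big)\Psi .
\end{equation}
We have $\cD\cB=-\cB\cD$, the operators $\hG_a$ commute with $\cB$ and $\cD$, and $m_k(\cD\Phi)\lesssim m_{k+1}(\Phi)$.
\end{lemma}

\begin{proof}
The chain rule gives $\gamma^\mu\del_\mu=c^{-1}\cB\del_s+s^{-1}\Gamma^aG_a$. The anticommutation relations give $\Gamma^a\alpha^a=\cB+2\gamma^0/y^0$. Hence
\[
s^{3/2}\gamma^\mu\del_\mu\psi=c^{-1}\cB\del_s\Psi+s^{-1}\big(\Gamma^a\hG_a+c^{-1}\Gamma^0\big)\Psi,
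\]
and \eqref{Psi} follows on multiplying the equation by $c\cB$. By \eqref{leibniz}, $\hG_a$ commutes with $\cB$ and $\gamma^\mu\del_\mu$. It also commutes with $s$ and $\del_s$, and therefore with $\cD$. Finally, $\Gamma^\mu=\gamma(X)$ for a vector $X$ with $X\cdot n=0$ and $|X|_n\le1$. So $\Gamma^\mu$ is bounded and anticommutes with $\cB$.
\end{proof}

If $\Phi=s^{3/2}\varphi$, then
\[
\|\Phi\|^2=\int_{\cH_s}\Big(\varphi^*\varphi-\frac{x^a}{ct}\varphi^*\alpha^a\varphi\Big)\rd x .
\]
This is the energy of \cite{DLW,DL}. In its estimate the large coefficients of \eqref{Psi} do not appear.

\begin{proposition}\label{energy}
Let $\Phi$ be smooth and rapidly decreasing in $y$, and let $i\del_s\Phi=(c^2\cB+cs^{-1}\cD+s^{-1}\cA)\Phi+s^{-1}F$. Then
\[
\frac{\rd}{\rd\tau}\|\Phi\|^2\le2\|F\|\,\|\Phi\| .
\]
\end{proposition}

\begin{proof}
We have $\del_\mu(\varphi^*\alpha^\mu\varphi)=2c^{-1}s^{-4}\im\langle\Phi,F\rangle_n$. Integrate between two hyperboloids, using $\rd x^0\rd x=cs^3\,\rd s\,\rd V$.
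\end{proof}

\subsection{Interpolation and Sobolev inequalities}

\begin{lemma}\label{sobolev}
Let $\Phi$ be smooth and rapidly decreasing in $y$.
\begin{itemize}
\item[(i)] $X_{k+1}(\Phi)^2\le X_k(\Phi)X_{k+2}(\Phi)$.
\item[(ii)] Let $M_k(y)$ be the supremum of $m_k(\Phi)(s,y)$ over a compact set of times $s$. Then $[M_k]_2\lesssim\|M_{k+2}\|_{L^2(\rd V)}$. In particular $[m_k(\Phi)]_2\lesssim X_{k+2}(\Phi)$.
\item[(iii)] Let $e$ be a unit tangent vector of $\HH$, and let $\del_e$ act on the Cartesian components of a vector field $X$. Then $|\del_eX|_n\lesssim|X|_n+\max_a|\cL_aX|_n$.
\end{itemize}
\end{lemma}

\begin{proof}
The field $G_a$ preserves $\rd V$, so $\hG_a$ is skew-symmetric. Thus $\|\hG_a\Phi'\|^2\le\|\Phi'\|\|\hG_a\hG_a\Phi'\|$, which gives (i).

By a rotation we may work at $y=(|y|,0,0)$, where $G_1$, $G_2/y^0$, $G_3/y^0$ are orthonormal. Therefore $|\nabla h|^2\le\sum_a|G_ah|^2$ for scalar functions, and the Leibniz rule gives $|\nabla M_k|\lesssim M_{k+1}$ almost everywhere. The embeddings $H^1\subset L^6$ and $W^{1,6}\subset L^\infty$ hold on $\HH$ uniformly in $c$, because the geometry is uniformly bounded. This proves (ii).

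For (iii), write $G_a-\cL_a=c^{-1}E_a$, where $E_a$ is the matrix generating the $a$-th boost. Conjugation by the boost along the first axis shows that, at our point, $E_1$, $E_2/y^0$ and $E_3/y^0$ have norm at most $2$ for $|\cdot|_n$.
\end{proof}

\subsection{Hidden structure of the current}

Let $\Psi$ solve \eqref{Psi}. We abbreviate $m_k=m_k(\Psi)$ and $X_k=X_k(\Psi)$, and set
\[
a_k(s)=\max_{|I|\le k}\sup_y s|\cL^IA|_n,\qquad
\Theta=\Psi+\frac1{2cs}\cB\cD\Psi,\qquad q=|\Theta|_n^2 .
\]
The first lemma removes the term $cs^{-1}\cD$ and shows that $q$ varies slowly along the rays $y=\text{const}$.

\begin{lemma}\label{FW}
We have
\begin{equation}\label{Theta}
\begin{gathered}
i\del_s\Theta=\Big(c^2\cB+\frac1s\cA\Big)\Theta+\frac1{s^2}\cR,\\
\cR=\frac12\cB\cD^2\Psi+\frac1{2c}\big([\cB\cD,\cA]\Psi-i\cB\cD\Psi\big).
\end{gathered}
\end{equation}
For $|I|\le k$, with constants depending only on $k$,
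\begin{equation}\label{q}
|G^I\del_sq|\lesssim s^{-2}(1+c^{-1}a_{k+1})m_{k+2}^2,\qquad
\big|G^I(q-|\Psi|_n^2)\big|\lesssim(cs)^{-1}m_{k+1}^2 .
\end{equation}
\end{lemma}

\begin{proof}
Since $\cD$ anticommutes with $\cB$,
\[
\Big(1+\frac{\cB\cD}{2cs}\Big)\Big(c^2\cB+\frac cs\cD\Big)=c^2\cB\Big(1+\frac{\cB\cD}{2cs}\Big)+\frac{\cB\cD^2}{2s^2}.
\]
This gives \eqref{Theta}. By self-adjointness, $\del_sq=2s^{-2}\im\langle\Theta,\cR\rangle_n$. Now apply \eqref{leibniz} and Lemma \ref{lem-eq}.
\end{proof}

Fix a smooth function $\chi_0:\RR\to[0,1]$ equal to $0$ on $(-\infty,1/2]$ and to $1$ on $[1,\infty)$. Let $\chi(s)=\chi_0(c(s-1))$, extended by zero outside the light cone. The next lemma shows that, to leading order, the current is $qn$.

\begin{lemma}\label{hidden}
There are vector fields $g_1,g_2$, supported where $s\ge1$ and in the support of $\Psi$, such that
\[
\chi\cJ(\Psi,\Psi)=\chi qn+c^{-2}\del_\tau g_1+c^{-1}g_2 .
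\]
For $|I|\le k$ they satisfy
\[
|\cL^Ig_1|_n\lesssim s^{-1}m_k^2,\qquad|\cL^Ig_2|_n\lesssim s^{-1}(1+a_k)m_{k+1}^2 .
\]
\end{lemma}

\begin{proof}
Let $\Phi_\pm=\frac12(1\pm\cB)\Phi$ and $Q=\cJ(\Psi_+,\Psi_-)$. At $y=0$ the matrices $\alpha^a$ exchange the eigenspaces of $\cB=\beta$. Hence, everywhere,
\[
\cJ(\Psi,\Psi)=|\Psi|_n^2\,n+2\re Q .
\]
Put $F=\cD\Psi+c^{-1}\cA\Psi$. Then $\del_s\Psi_\pm=\mp ic^2\Psi_\pm-ics^{-1}F_\pm$, and so
\[
\del_sQ=2ic^2Q+cs^{-1}Q',\qquad Q'=i\cJ(F_+,\Psi_-)-i\cJ(\Psi_+,F_-).
\]
Thus $2\re Q=c^{-2}\del_s\im Q-(cs)^{-1}\im Q'$. The identity in the lemma holds with
\[
g_1=\chi s^{-1}\im Q,\qquad
g_2=c\chi(|\Psi|_n^2-q)n+c^{-1}(g_1-\chi'\im Q)-\chi s^{-1}\im Q' .
\]
The bounds follow from \eqref{leibniz}, \eqref{q} and $|\chi'|\lesssim c/s$.
\end{proof}

\subsection{Estimates for retarded potentials}

Let $g$ be a vector field vanishing for $s\le1$. For a given point $(s,y)$, we write $h^{\ret}$ for the value of a function $h$ at $(se^{-\rho/c},y')$, where $\rho=\rho(y,y')$. The retarded solution of $(c^{-2}\del_t^2-\Delta)X=s^{-3}g$ is $X=s^{-1}\cI g$, where
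\begin{equation}\label{Kirchhoff}
\cI g(s,y)=\int\frac{g^{\ret}}{4\pi c\sinh(\rho/c)}\,\rd V(y').
\end{equation}
To see this, we may assume $y=0$. On the backward light cone of $(s,0)$, the hyperbolic time is $se^{-\rho/c}$ and the radius is $r=cs(1-e^{-2\rho/c})/2$. Kirchhoff's measure $r\,\rd r\,\rd\omega$ therefore equals $cs^2e^{-3\rho/c}\sinh(\rho/c)\,\rd\rho\,\rd\omega$. Since $\rd V=c^2\sinh^2(\rho/c)\,\rd\rho\,\rd\omega$, we obtain \eqref{Kirchhoff}. By Lorentz invariance, $\cI$ commutes with $\cL_a$.

\begin{lemma}\label{retarded}
With absolute constants, we have
\begin{align}
|\cI g|_n&\lesssim\int(1+\rho^{-1})|g|_n^{\ret}\,\rd V,\label{ret1}\\
|\cI\del_\tau g|_n&\lesssim c\int(1+\rho^{-1})^2\big(|g|_n+\max_a|\cL_ag|_n\big)^{\ret}\,\rd V .\label{ret2}
\end{align}
Moreover, suppose that $|\Phi_1|_n\le h_1(y)$ and $|\Phi_3|_n\le h_3(y)$ for $0\le\tau\le\tau_1$. Then
\begin{equation}\label{ret3}
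\int_0^{\tau_1}\big\|\gamma\big(\cI[\chi\cJ(\Phi_1,\Phi_2)]\big)\Phi_3\big\|^2\rd\tau
\lesssim[h_1]_2^2\,[h_3]_2^2\int_0^{\tau_1}\|\Phi_2\|^2\,\rd\tau .
\end{equation}
The same bound holds with $\cJ(\Phi_2,\Phi_1)$ in place of $\cJ(\Phi_1,\Phi_2)$.
\end{lemma}

\begin{proof}
The first bound follows from \eqref{pointwise} and
\[
\frac{e^{\rho/c}}{c\sinh(\rho/c)}\le\frac1\rho+\frac2c\le1+\frac1\rho .
\]
For the second, use polar coordinates about $y$, and let $e$ be the radial unit vector. Then $(\del_\tau g)^{\ret}=c(\del_eg)^{\ret}-c\,\del_\rho(g^{\ret})$. An integration by parts in $\rho$, which produces no boundary terms, gives
\[
\cI\del_\tau g=\frac c{4\pi}\iint\Big(c\sinh(\rho/c)(\del_eg)^{\ret}+\cosh(\rho/c)g^{\ret}\Big)\rd\rho\,\rd\omega .
\]
Now \eqref{ret2} follows from the kernel bound above and Lemma \ref{sobolev}(iii).

Finally, \eqref{ret1}, \eqref{kernel} and the Cauchy--Schwarz inequality give
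\[
\big|\cI[\chi\cJ(\Phi_1,\Phi_2)]\big|_n^2\lesssim[h_1]_2^2\int(\chi|\Phi_2|_n^2)^{\ret}\,\rd V .
\]
For fixed $y$ and $y'$, the retardation is a translation in $\tau$. So, for every $y$, the integral of the right side over $[0,\tau_1]$ is at most $[h_1]_2^2\int_0^{\tau_1}\|\Phi_2\|^2\rd\tau$. Multiply by $h_3(y)^2$ and integrate in $y$.
\end{proof}

\subsection{The limit system}

For $\lambda\ge1$, put $s=1+\lambda(t-1)$ and $v=s^{-3/2}e^{i\lambda\beta|x|^2/(2s)}w(s,x/s)$. Then \eqref{SP} becomes
\begin{equation}\label{w}
i\lambda\del_sw=-\frac{\beta}{2s^2}\Delta w+\frac1sUw,\qquad U=\frac1{4\pi|y|}*|w|^2 .
\end{equation}
Suppose that $\|w\|_{L^2}+\|w\|_{L^\infty}\le M$ on $[1,s]$. Then $\|\nabla U\|_{L^\infty}\lesssim M^2$ and $\|\nabla U\|_{H^{k-1}}\lesssim M\|w\|_{H^{k-1}}$ for $k\ge1$. Moser's commutator estimate gives
\[
\frac{\rd}{\rd\tau}\|w\|_{H^k}\lesssim\lambda^{-1}M^2\|w\|_{H^{k-1}} .
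\]
Since the $L^2$ norm is conserved, induction on $k$ yields
\begin{equation}\label{wHk}
\|w(s)\|_{H^k}\lesssim\|w(1)\|_{H^k}(1+\lambda^{-1}M^2\log s)^k .
\end{equation}

\begin{proof}[Proof of Proposition \ref{examples}]
Take $M=C'\|w(1)\|_{H^4}$ and $\epsilon_0=C'^{-2}$, so that $M^2\le\lambda$. By \eqref{w}, $\del_s|w|\le s^{-2}|\Delta w|$. As long as the bound by $M$ holds, \eqref{wHk} with $k=4$ therefore gives $\|w\|_{L^2}+\|w\|_{L^\infty}\le C\|w(1)\|_{H^4}$, with an absolute constant $C$. Choose $C'=2C$. By continuity the bound holds for all $s$, and this implies \eqref{disp}.
\end{proof}

From now on $\lambda=1$, so that $w$ is the function in \eqref{lens}.

\begin{lemma}\label{limit}
Assume \eqref{disp}. Every Schwartz seminorm of $w(s)$, and every norm $\|\nabla^jU\|_{L^\infty}$, is $O(\ell^p)$. Every Schwartz seminorm of $\del_s|w|^2$ is $O(s^{-7/4})$. In particular $|w|^2$ is bounded in the Schwartz class.
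\end{lemma}

\begin{proof}
The bounds for $\|w\|_{H^k}$ and $\nabla^jU$ follow from \eqref{wHk}. Let $N_{j,k}$ be the sum of the $L^2$ norms of $w$ with at most $j$ powers of $y$ and at most $k$ derivatives, and let $N_{j,-1}=0$. For $j\ge1$, equation \eqref{w} gives
\[
\del_sN_{j,k}\lesssim s^{-2}N_{j-1,k+1}+s^{-1}\ell^pN_{j,k-1}.
\]
We conclude by induction on $j$, and then on $k$. The last assertions follow from $\del_s|w|^2=-s^{-2}\im(w^*\beta\Delta w)$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{sec3}

In this section $C_k$ denotes a constant depending only on $k$ and the data. We assume throughout that $c$ is large.

\subsection{The initial layer}

Let $\psi_0,\mathbf a_0,\mathbf a_1$ be supported in $|x|\le R$, and put $\theta=c(t-1)$. By finite speed of propagation, $\psi$ is supported in
\[
\cK=\{\theta\ge0,\ |x|\le R+\theta\}.
\]
On $\cK$ we have $s/(y^0+|y|/c)=t-|x|/c\ge1/2$. A direct computation also bounds $s^2$ from below, and we obtain
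\begin{equation}\label{support}
s\ge y^0/2,\qquad s^2\ge1+\theta/c-R^2/c^2\qquad\text{on }\cK .
\end{equation}
In particular, on $\cK$, the condition $s\le1+1/c$ implies $\theta\le3$, and $s\le1$ implies $\theta\le R^2/c$.

\begin{lemma}\label{layer}
Fix $k$. For large $c$ the solution exists for $0\le\theta\le3$. It satisfies $|\hG^I\psi|\le C_k$ there for $|I|\le k$, and
\begin{equation}\label{start}
\psi=e^{-ic^2(t-1)\beta}\psi_0+O(c^{-1})\qquad\text{on }\cK\cap\{s\le1\}.
\end{equation}
As long as the solution exists, we have on $\cK\cap\{s\ge1\}$
\begin{equation}\label{Asplit}
sA=s\Ain+\cI[\chi\cJ(\Psi,\Psi)].
\end{equation}
The field $\Ain$ is defined for all $s\ge1$, has compact support on each $\cH_s$, vanishes where $s\ge4y^0$, and satisfies
\begin{equation}\label{Ain}
s|\cL^I\Ain|_n\le C_k\Big(\frac1c+\frac1{1+c\tau}\Big),\qquad|I|\le k .
\end{equation}
\end{lemma}

\begin{proof}
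In the time variable $\theta$ the equations are
\[
i\del_\theta\psi=-i\alpha^a\del_a\psi+c\beta\psi+c^{-1}\beta\gamma(A)\psi,\qquad(\del_\theta^2-\Delta)A=\cJ(\psi,\psi).
\]
The term $c\beta\psi$ drops out of the standard $H^j$ energy estimates, and the coupling in the first equation is $O(c^{-1})$. So the solution exists for $0\le\theta\le3$, with $\psi$, $A-A|_{\theta=0}$ and $\del_\theta A$ bounded in $H^j$ for any fixed $j$. By the equations and induction, products of $\del_x$ and $c^{-1}\del_\theta$ applied to $\psi$, $A$ and $\del_\theta A$ are bounded. Since $G_a=t\del_a+x^ac^{-1}\del_\theta$, this bounds $\hG^I\psi$. Also $\del_\theta(e^{ic\theta\beta}\psi)=O(1)$, which gives \eqref{start}.

The difference between $A$ and the retarded potential of $\chi\cJ(\psi,\psi)$ is a sum $A'+(V,0)$. Here $A'$ has source $(1-\chi)\cJ(\psi,\psi)$ and Cauchy data $(0,\mathbf a_0)$, $(0,\mathbf a_1)$. The function $V$ is the free wave with Coulomb data, namely
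\[
V(\theta,x)=\int_{|x-x'|>\theta}\frac{|\psi_0(x')|^2}{4\pi|x-x'|}\,\rd x' .
\]
It vanishes for $\theta\ge|x|+R$, and $W=-\del_\theta V$ is the free wave with data $(0,|\psi_0|^2)$. Hence, on $\cK$, the function $V$ coincides with
\[
\widetilde V(\theta,x)=\int_0^{2R}W(\theta+\theta',x)\,\rd\theta',
\]
which is a free wave with data in $C_c^\infty$. Set $\Ain=A'+(\widetilde V,0)$.

Each $\cL^I\Ain$ solves a wave equation whose source $(1-\chi)\cL^I\cJ(\psi,\psi)$ is bounded and supported in $\cK\cap\{\theta\le3\}$. Its Cauchy data are supported in $|x|\le3R$ and are bounded in $C^1$, by the first paragraph. Kirchhoff's formula shows that $|\cL^I\Ain|\le C_k(1+\theta)^{-1}$, with support in $|\theta-|x||\le3R+6$. If $s\ge4y^0$, then $\theta-|x|\ge c$, so $\Ain=0$. Finally, $s|X|_n\le2t|X|$, and $t\ge s$ gives
\[
\frac t{1+c(t-1)}\le\frac s{1+c(s-1)}\le\frac1c+\frac1{1+c\tau}.\qedhere
\]
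\end{proof}

From now on we define $A$ by \eqref{Asplit} for all $y$. This changes $A$ only outside $\cK$, so \eqref{Psi} still holds.

\subsection{Bootstrap assumptions and energy bounds}

Let $M_k(s,y)=\sup_{1\le s'\le s}m_k(s',y)$. We assume that the solution exists for $1\le s<s_1$ and satisfies there
\begin{equation}\label{boot}
[M_0(s)]_2\le\Lambda_0,\qquad a_K(s)\le\Lambda_1 .
\end{equation}
The constants will be fixed in the order $\Lambda_0$, $K$, $\Lambda_1$. Let $C_*=C\Lambda_0^2$, where $C$ is an absolute constant determined below. We require that
\begin{equation}\label{K}
50\cdot6\,(C_*+1)<K-8 .
\end{equation}
Constants implicit in $\lesssim$ and $O(\cdot)$ may now depend on $\Lambda_0,K,\Lambda_1$ and the data, but not on $c$, $s$ or $s_1$.

We first control the maximal functions $M_k$ by the energies.

\begin{lemma}\label{maximal}
For $k\le2K$ we have
\[
[M_k(s)]_2\lesssim1+\int_0^{\tau}\big(X_{k+4}+X_{k+3}(\cA\Psi)\big)\,\rd\tau' .
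\]
\end{lemma}

\begin{proof}
Let $j=k+2$ and $h=m_{j+2}+m_{j+1}(\cA\Psi)$. The terms containing $\cA$ in \eqref{Theta} add up to $s^{-1}(1+(2cs)^{-1}\cB\cD)\cA\Psi$, and $c^2\cB$ is self-adjoint. Hence $\del_\tau|\hG^I\Theta|_n\lesssim h$ for $|I|\le j$. Likewise, \eqref{Psi} gives $c^{-1}\del_\tau|\hG^I\Psi|_n\lesssim h$ for $|I|\le j+1$. Since $m_j\lesssim m_j(\Theta)+c^{-1}m_{j+1}$, we obtain
\[
M_j(s,y)\lesssim m_{j+1}(1,y)+\int_0^\tau h\,\rd\tau' .
\]
Take the norm in $L^2(\rd V)$, and apply Lemmas \ref{layer} and \ref{sobolev}(ii).
\end{proof}

\begin{proposition}\label{high}
Under \eqref{boot} and \eqref{K},
\[
X_{K+6}\lesssim s^{1/50},\qquad[M_{K+2}]_2\lesssim s^{1/40},\qquad a_{K+2}\lesssim s^{1/20}.
\]
\end{proposition}

\begin{proof}
The field $\hG^I\Psi$ satisfies the equation in Proposition \ref{energy} with
\[
F_I=\sum_{I_1\ne\emptyset}\cB\gamma(s\cL^{I_1}A)\,\hG^{I_2}\Psi .
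\]
The sum runs over the splittings of $I$ into two subwords $I_1,I_2$.

\emph{Low orders.} For $1\le|I|=k\le K$, we have $\|F_I\|\lesssim X_{k-1}$ by \eqref{boot}. Since $X_0$ is constant, induction gives $X_k+X_k(\cA\Psi)\lesssim\ell^k$. By Lemma \ref{maximal},
\begin{equation}\label{low}
[M_{K-4}]_2\lesssim\ell^{K+1}.
\end{equation}

\emph{High orders.} Let $K<|I|=k\le N:=2K-8$. The terms of $F_I$ with $|I_1|\le K$, and the terms coming from $\Ain$, are $O(X_{k-1})$ in norm. By \eqref{Asplit}, every other term has the form
\[
\cB\gamma\big(\cI[\chi\cJ(\hG^{I_3}\Psi,\hG^{I_4}\Psi)]\big)\hG^{I_2}\Psi,\qquad|I_2|+|I_3|+|I_4|=k,
\]
with $|I_2|\le K-4$ and $\min(|I_3|,|I_4|)\le K-4$. We apply \eqref{ret3}, taking for $\Phi_2$ the factor of the current with more derivatives.

In exactly two terms this factor is $\hG^I\Psi$. The other two factors are then undifferentiated, and we use the first bound in \eqref{boot}. In all remaining terms $\Phi_2$ has order at most $k-1$, and we use \eqref{low}. With $L^2_\tau$ denoting the norm over $[0,\tau]$, we get
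\begin{equation}\label{FI}
\big\|\|F_I\|\big\|_{L^2_\tau}\le C_*\big\|\|\hG^I\Psi\|\big\|_{L^2_\tau}+O(\ell^{2K+2})\|X_{k-1}\|_{L^2_\tau}.
\end{equation}
Here $C_*$ is an absolute multiple of $\Lambda_0^2$. In particular it does not depend on $K$ or $\Lambda_1$. Proposition \ref{energy} now yields
\[
\|\hG^I\Psi(s)\|^2\le C_k+(2C_*+1)\int_0^\tau\|\hG^I\Psi\|^2\,\rd\tau'+O(\ell^{4K+4})\int_0^\tau X_{k-1}^2\,\rd\tau' .
\]
By Gr\"onwall's lemma and induction on $k$, we obtain $X_k^2\lesssim\ell^ps^{2C_*+1}$. Thus $X_N\lesssim s^{C_*+1}$.

\emph{Interpolation.} By Lemma \ref{sobolev}(i),
\[
X_{K+6}\le X_K^{1-\vartheta}X_N^{\vartheta},\qquad\vartheta=\frac6{K-8}.
\]
With \eqref{K}, this gives $X_{K+6}\lesssim s^{1/50}$. Since $\hG^I(\cA\Psi)=\cA\hG^I\Psi+F_I$, the bound \eqref{FI} gives $\|X_{K+5}(\cA\Psi)\|_{L^2_\tau}\lesssim\ell^ps^{1/50}$. Lemma \ref{maximal} then bounds $M_{K+2}$. Finally, $a_{K+2}\lesssim1+[M_{K+2}]_2^2$ by \eqref{Asplit}, \eqref{ret1} and \eqref{kernel}.
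\end{proof}

Define
\[
\fm(y)=\sup_{1\le s<s_1}s^{-1/10}m_{K+2}(s,y).
\]
Summing over dyadic intervals in $s$, we get $[\fm]_2\lesssim1$. By \eqref{q},
\begin{equation}\label{qdecay}
|\del_sq|\lesssim s^{-7/4}\fm^2,\qquad\big|q-|\Psi|_n^2\big|\lesssim c^{-1}s^{-3/4}\fm^2 .
\end{equation}

\subsection{Refined estimates for the potential}

By Lemma \ref{hidden}, we can write
\begin{equation}\label{Adec}
sA=s\Ain+\cI[\chi qn]+\cE,\qquad\cE=\cI[c^{-2}\del_\tau g_1+c^{-1}g_2].
\end{equation}
The bounds of that lemma, together with \eqref{ret1}, \eqref{ret2} and \eqref{kernel}, give for $|I|\le K$
\begin{equation}\label{E}
|\cL^I\cE|_n\lesssim\frac1c\int(1+\rho^{-1})^2\big(\mathbf 1_{\cK\cap\{s\ge1\}}\,s^{-3/4}\fm^2\big)^{\ret}\rd V\lesssim\frac1c .
\end{equation}

\begin{proposition}\label{refined}
There are constants $C_k'\ge1$, depending only on $k$ and the data, such that under \eqref{boot}
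\begin{align*}
[M_0]_2^2&\le C_0'\Big(1+\int_1^{s_1}X_4^2\,\frac{\rd s}{s^2}\Big)+O(c^{-1}),\\
a_K&\le C_K'\Big(1+\int_1^{s_1}X_{K+4}^2\,\frac{\rd s}{s^2}\Big)+O(c^{-1}).
\end{align*}
\end{proposition}

\begin{proof}
Let $k\le K$. Integrate the first bound in \eqref{q} along rays. Lemma \ref{sobolev}(ii) gives $[m_{k+2}^2]_1\le C_kX_{k+4}^2$, and Proposition \ref{high} controls the term containing $c^{-1}a_{k+1}$. Hence
\[
\Big[\sup_{s<s_1}\max_{|I|\le k}|G^Iq|\Big]_1\le C_k\Big(1+\int_1^{s_1}X_{k+4}^2\,\frac{\rd s}{s^2}\Big)+O(c^{-1}).
\]
For $k=0$, this and \eqref{qdecay} give the first claim. For the second, take $k=K$ and note that $\cL^I(\chi qn)=\chi(G^Iq)n$. Then use \eqref{Adec}, \eqref{Ain}, \eqref{ret1}, \eqref{kernel} and \eqref{E}.
\end{proof}

Next we remove the retardation. For a scalar function $h$ on $\HH$, let
\[
\cU[h](y)=\int\frac{h(y')}{4\pi\rho}\,\rd V(y').
\]

\begin{lemma}\label{coulomb}
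In the operator norm associated with $|\cdot|_n$,
\[
\big|\cA-\cU[|\Psi(s)|_n^2]\big|\lesssim\frac1c+\frac1{1+c\tau}.
\]
\end{lemma}

\begin{proof}
By \eqref{Ain} and \eqref{E}, it suffices to consider $\cI[\chi qn]$. Recall that $q\lesssim\fm^2$, by \eqref{qdecay}. We have $n(y')=\cosh(\rho/c)n(y)+\sinh(\rho/c)e$, where $e\cdot n(y)=0$ and $|e|_{n(y)}=1$. Therefore
\[
\Big|\frac{n(y')}{c\sinh(\rho/c)}-\frac{n(y)}\rho\Big|_{n(y)}\le\frac2c,
\]
and so
\[
\cI[\chi qn]=n\int\frac{(\chi q)^{\ret}}{4\pi\rho}\,\rd V+O(c^{-1}).
\]
If $\rho\le c\tau-1$, then $\chi^{\ret}=1$. In this region \eqref{qdecay} gives $|q^{\ret}-q(s,y')|\lesssim c^{-1}\rho\,\fm(y')^2$, which contributes $O(c^{-1})$. The complementary region contributes at most a multiple of
\[
\int_{\rho\ge c\tau-1}\rho^{-1}\fm^2\,\rd V\lesssim\frac1{1+c\tau}.
\]
Finally, we replace $q$ by $|\Psi|_n^2$ using \eqref{qdecay}, and note that $\cB\gamma(n)=I_4$.
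\end{proof}

\subsection{Comparison with the limit and conclusion}

Set $\Phi_0(s,y)=S(y)e^{-ic^2(s-1)\beta}w(s,y)$ and $\kappa_0=1/(K+6)$.

\begin{proposition}\label{compare}
Under \eqref{boot}, we have
\[
X_{K+4}(\Psi-\Phi_0)\lesssim s^pc^{-\kappa_0},\qquad
X_k(\Phi_0)\le\|w\|_{H^k}+O(\ell^pc^{-1})\quad(k\le K+6).
\]
Moreover $|\cA-U|\lesssim s^pc^{-1/2}$ for $s\ge2$ and $|y|\le\sqrt c$.
\end{proposition}

\begin{proof}
The matrices $S^{\pm1}$, $\cB$, $\Gamma^\mu$ and the function $y^0$ are smooth functions of $y/c$, with polynomially bounded derivatives. At $y=0$ we have $\cB\Gamma^a=\alpha^a$. Hence, as operators on the Schwartz class,
\[
S^{-1}\hG_aS=\del_a+O(c^{-1}),\qquad S^{-1}\cD S=-i\alpha^a\del_a+O(c^{-1}),\qquad S^{-1}\cD^2S=-\Delta+O(c^{-1}).
\]
With Lemma \ref{limit}, this proves the bound for $X_k(\Phi_0)$.

Let $\Phi=\Phi_0-(2cs)^{-1}\cB\cD\Phi_0$. The algebra used in Lemma \ref{FW} gives
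\[
\Big(i\del_s-c^2\cB-\frac cs\cD\Big)\Phi
=\Big(1-\frac{\cB\cD}{2cs}\Big)(i\del_s-c^2\cB)\Phi_0-\frac{\cB\cD^2\Phi_0}{2s^2}+\frac{i\cB\cD\Phi_0}{2cs^2}.
\]
Since $\cB S=S\beta$, we have $(i\del_s-c^2\cB)\Phi_0=Se^{-ic^2(s-1)\beta}i\del_sw$. By \eqref{w}, the right side above therefore equals $s^{-1}U\Phi$, up to an error of norm $O(c^{-1}s^{-1}\ell^p)$.

The metric of $\HH$ lies between $(y^0)^{-2}|\rd y|^2$ and $|\rd y|^2$, and balls centred at $0$ are geodesically convex. So $\rho\le|y-y'|\le\rho\max(y^0,y'^0)$. It follows that
\begin{equation}\label{UU}
\big|\cU[|\Phi|_n^2]-U\big|\lesssim\ell^p\big(c^{-1}+c^{-2}|y|^2\big).
\end{equation}
Applying Proposition \ref{energy} to $\Psi-\Phi$, we obtain
\[
\frac{\rd}{\rd\tau}\|\Psi-\Phi\|\lesssim\big\|\big(\cA-\cU[|\Phi|_n^2]\big)\Phi\big\|+\ell^pc^{-1}.
\]
Both $[|\Psi|_n]_2$ and $[|\Phi|_n]_2$ are bounded. By the Cauchy--Schwarz inequality and \eqref{kernel},
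\begin{equation}\label{lip}
\big|\cU[|\Psi|_n^2]-\cU[|\Phi|_n^2]\big|\lesssim\|\Psi-\Phi\| .
\end{equation}
Together with Lemma \ref{coulomb}, this gives
\[
\frac{\rd}{\rd\tau}\|\Psi-\Phi\|\lesssim\|\Psi-\Phi\|+\frac{\ell^p}c+\frac1{1+c\tau}.
\]
On $\cH_1\cap\cK$ we have $y=x$ and $c^2(t-1)=|x|^2/2+O(c^{-2})$. Since $w(1)=e^{-i\beta|x|^2/2}\psi_0$, the bound \eqref{start} shows that $\|\Psi-\Phi\|=O(c^{-1})$ at $s=1$. Gr\"onwall's lemma yields $\|\Psi-\Phi\|\lesssim s^pc^{-1/2}$, and the same bound holds for $\Psi-\Phi_0$. Interpolating with the bounds for $X_{K+6}$ proves the first claim. The last claim follows from Lemma \ref{coulomb}, \eqref{UU} and \eqref{lip}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
By Lemma \ref{limit}, the numbers
\[
E_k=\int_1^\infty\big(1+\|w(s)\|_{H^{k+4}}\big)^2\,\frac{\rd s}{s^2}
\]
are finite. Choose $\Lambda_0^2=4C_0'(E_0+3)$, then $K$ satisfying \eqref{K}, and then $\Lambda_1=2C_K'(E_K+3)$. By Lemma \ref{layer}, we may take the $C_k'$ so large that \eqref{boot} holds with strict inequalities at $s=1$. Let $[1,s_1)$ be the maximal interval on which the solution exists and satisfies \eqref{boot}.

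By Proposition \ref{high}, there is $T$, independent of $c$ and $s_1$, such that the integral of $s^{-2}X_{K+4}^2$ over $T\le s<s_1$ is at most $1$. By Proposition \ref{compare}, if $c$ is large, then $X_{k+4}\le1+\|w\|_{H^{k+4}}$ for $k\le K$ and $s<\min(T,s_1)$. Hence
\[
\int_1^{s_1}X_{k+4}^2\,\frac{\rd s}{s^2}\le E_k+1,\qquad k=0,K .
\]
For large $c$, Proposition \ref{refined} now gives $[M_0]_2\le\Lambda_0/2$ and $a_K\le\Lambda_1/2$.

Suppose that $s_1<\infty$. The set $\cK\cap\{s\le s_1\}$ is compact, and $\psi$ and $A$ are bounded on the part where $s<s_1$. For fixed $c$ the system is semilinear, with nonlinearities containing no derivatives. The standard continuation criterion therefore extends the solution past $\cH_{s_1}$, and \eqref{boot} continues to hold for a while. This is a contradiction, so $s_1=\infty$. The original potential is then defined for all $t\ge1$ by its linear wave equation. Uniqueness follows from the local theory.

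It remains to prove the decay. The region $t\ge2$, $|x|\le ct/2$ lies in $\cK$ and has $y^0\le2$, so the bound for $A$ follows from $a_0\le\Lambda_1$. For the spinor we claim that
\begin{equation}\label{tail}
|\Psi(s,y)|_n\lesssim(y^0)^{-5/2}.
\end{equation}
By \eqref{boot}, we may assume $y^0>2$. By \eqref{support}, $\Psi(s,y)$ then vanishes for $s<y^0/2$. Commuting \eqref{Theta} with $\hG^I$, where $|I|=j\le4$, gives
\[
\del_s|\hG^I\Theta|_n\lesssim s^{-2}m_{j+2}+s^{-1}m_{j-1}(\Theta).
\]
The last term is absent if $j=0$. Suppose that $k\le4$ and that $m_{k+2}\le Ms^{1/10}$ along the ray. We integrate from $y^0/2$, argue by induction on $j\le k$, and use $m_k\lesssim m_k(\Theta)+s^{-1}m_{k+1}$. This gives
\[
m_k\lesssim M(y^0)^{-9/10}\ell^k .
\]
We know that $m_6\lesssim s^{1/10}$. Applying the last step with $k=4$, $2$ and $0$ in turn, we get $|\Psi|_n\lesssim(y^0)^{-27/10}$, which proves \eqref{tail}.

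Finally, $\Psi^*\Psi\le2y^0|\Psi|_n^2$. So for $s\ge1$,
\begin{equation}\label{convert}
t^3|\psi|^2=(y^0)^3\Psi^*\Psi\le2(y^0)^4|\Psi|_n^2\lesssim1 .
\end{equation}
The region $s\le1$ is covered by Lemma \ref{layer}.
\end{proof}

\section{Convergence of the charge density}\label{sec4}

All estimates of Section \ref{sec3} now hold with $s_1=\infty$. In what follows $\kappa>0$ may decrease from line to line. Let $T=c^{\kappa_1}$, with $\kappa_1>0$ so small that $T^p\le c^{\kappa_0/2}$ for the exponent $p$ of Proposition \ref{compare}. By that proposition and Lemma \ref{sobolev}(ii),
\begin{equation}\label{early}
\big|S^{-1}\Psi-e^{-ic^2(s-1)\beta}w\big|\lesssim c^{-\kappa},\qquad1\le s\le T .
\end{equation}
For $s\ge T$, the densities $|\Psi|_n^2$ and $|w|^2$ change by $O(T^{-3/4})$ along each ray, by \eqref{qdecay} and Lemma \ref{limit}. Consequently
\begin{equation}\label{density}
\big||\Psi(s,y)|_n^2-|w(s,y)|^2\big|\lesssim c^{-\kappa}\qquad\text{for all }s\ge1,\ y\in\RR^3 .
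\end{equation}

\begin{proof}[Proof of Theorem \ref{thm2}]
Recall that $t^3|v(t,x)|^2=|w(t,x/t)|^2$. By Lemma \ref{limit}, $|w|^2$ is bounded in the Schwartz class and is Lipschitz in $(\tau,y)$. We prove the $L^\infty$ bound in three regions.

\emph{The region $s\ge1$, $|y|\le\sqrt c$.} Here $y^0=1+O(c^{-1})$ and $\Psi^*\Psi=(1+O(c^{-1/2}))|\Psi|_n^2$. Also $(t,x/t)=(y^0s,y/y^0)$. By \eqref{density}, both $t^3|\psi|^2$ and $t^3|v|^2$ equal $|w(s,y)|^2+O(c^{-\kappa})$.

\emph{The region $s\ge1$, $|y|\ge\sqrt c$.} Here $|x|/t\gtrsim\sqrt c$, so $t^3|v|^2\lesssim c^{-1}$. By \eqref{density}, \eqref{tail} and \eqref{convert},
\[
t^3|\psi|^2\lesssim(y^0)^4\min\big(c^{-\kappa},(y^0)^{-5}\big)\le c^{-\kappa/5}.
\]

\emph{The region $|x|^2>c^2(t^2-1)$.} Here $t^3|\psi|^2=|\psi_0(x)|^2+O(c^{-1})$. This follows from \eqref{start} in $\cK$, and both densities vanish outside $\cK$. If $|x|/t\ge\sqrt c$, then $\psi_0(x)=0$ and $t^3|v|^2\lesssim c^{-1}$. Otherwise $t=1+O(c^{-1})$, and $t^3|v|^2=|\psi_0(x)|^2+O(c^{-1/2})$.

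For the $L^1$ bound, we use that the two densities have the same integral. For every $r\ge1$,
\[
\big\||\psi|^2-|v|^2\big\|_{L^1}=2\int\big(|v|^2-|\psi|^2\big)_+\rd x
\lesssim r^3c^{-\kappa}+\int_{|x|\ge rt}|v|^2\,\rd x\lesssim r^3c^{-\kappa}+r^{-1}.
\]
We take $r=c^{\kappa/4}$.
\end{proof}

\section{Modified scattering for the Dirac field}\label{sec5}

By \eqref{qdecay}, $q$ converges along each ray to a function $q_\infty\lesssim\fm^2$. The potential generated by this freely moving charge is described by
\[
\cA_\infty(y)=\cB\gamma\Big(\int\frac{q_\infty(y')\,n(y')}{4\pi c\sinh(\rho/c)}\,\rd V(y')\Big).
\]
Splitting $n(y')$ as in Lemma \ref{coulomb}, we find
\[
\cA_\infty=U^c_\infty+\cW,\qquad U^c_\infty(y)=\int\frac{\coth(\rho/c)}{4\pi c}\,q_\infty(y')\,\rd V(y').
\]
The function $U^c_\infty$ is bounded. The matrix $\cW(y)$ anticommutes with $\cB$ and is $O(c^{-1})$.

\begin{lemma}\label{Ainfty}
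We have $|\cA(s,y)-\cA_\infty(y)|\lesssim(y^0/s)^{1/4}$.
\end{lemma}

\begin{proof}
Both matrices are bounded, so we may assume $s\ge32y^0$. Then $\Ain=0$, and $s_*:=(s/(8y^0))^{1/2}\ge2$. Given $y'$, let $s'=se^{-\rho/c}$. Since $e^{\rho/c}\le4y^0y'^0$, we have $s'y'^0/2\ge s_*^2$. So either $s'\ge s_*$, or else, by \eqref{support}, the ray through $y'$ does not meet $\cK$ before time $s_*$.

It follows from \eqref{E} that $|\cE|_n\lesssim s_*^{-3/4}$. Moreover, in both cases,
\[
\big|q_\infty(y')-(\chi q)^{\ret}\big|\le\int_{s_*}^\infty|\del_sq(s'',y')|\,\rd s''\lesssim s_*^{-3/4}\fm(y')^2 .
\]
We conclude by \eqref{Adec}, the kernel bound in Lemma \ref{retarded}, and \eqref{kernel}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
By \eqref{tail} and \eqref{support}, $(y^0)^{1/4}|\Theta|_n$ is bounded. Hence \eqref{Theta} and Lemma \ref{Ainfty} give
\[
i\del_s\Theta=\Big(c^2\cB+\frac1s(U^c_\infty+\cW)\Big)\Theta+O(s^{-5/4}).
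\]
Let $\Theta'=\Theta+(2c^2s)^{-1}\cB\cW\Theta$. Since $\cW$ is independent of $s$ and anticommutes with $\cB$, the computation of Lemma \ref{FW} yields
\[
i\del_s\Theta'=\Big(c^2\cB+\frac1sU^c_\infty\Big)\Theta'+O(s^{-5/4}).
\]
Thus $e^{i(c^2(s-1)\cB+U^c_\infty\log s)}\Theta'$ converges at the rate $s^{-1/4}$, uniformly in $y$ and $c$. We have $\Theta'-\Psi=O(s^{-1/2})$ and $\cB S=S\beta$. So $f^c$ converges at the same rate.

By Lemma \ref{limit}, $U(s)$ converges uniformly to a bounded function $U_\infty$, at the rate $s^{-3/4}$. Equation \eqref{w} then gives $\del_sf=O(s^{-7/4})$, so $f$ converges as claimed.

It remains to compare the two profiles. Let $T=c^{\kappa_1}$ be as in Section \ref{sec4}, and suppose first that $|y|\le\sqrt c$. At time $T$, Proposition \ref{compare} and Lemma \ref{Ainfty} give
\[
|U^c_\infty-U_\infty|\lesssim|\cW|+|\cA_\infty-\cA(T)|+|\cA(T)-U(T)|+|U(T)-U_\infty|\lesssim c^{-\kappa}.
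\]
For $s\le T$, this bound and \eqref{early} imply $|f^c-f|\lesssim c^{-\kappa}(1+\log T)$. For $s\ge T$, each profile changes by $O(T^{-1/4})$. If instead $|y|\ge\sqrt c$, then $|f|=|w|\lesssim c^{-1}$, and $|f^c|=|\Psi|_n\lesssim c^{-\kappa}$ by \eqref{density}. After decreasing $\kappa$, the proof is complete.
\end{proof}

\end{document}
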